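\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sn}{\mathbb S_n}
\newcommand{\m}{\mathfrak m}
\newcommand{\bp}[1]{BP\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}

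\title[Euler characteristics of finite spectra]{Euler characteristics of finite spectra and finite subgroups of the Morava stabiliser group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chebolu refined the chromatic tower of finite $p$-local spectra by congruence conditions on the $\bp{n}$ Euler characteristic. The smallest positive value of this characteristic on spectra of type $n+1$ is unknown, and Levy has proposed that it is the order of a maximal finite $p$-subgroup of the $n$th Morava stabiliser group. We prove, at every prime and every height, that this order divides the Euler characteristic of every finite spectrum of type $n+1$. Carrick and Hill had proved this for cyclic subgroups at the prime $2$, using connective models of higher real $K$-theory. Our proof needs no such models. It uses a $p$-adic length function for equivariant modules of infinite length, defined by a Lefschetz residue formula. We do not prove that the bound is always attained.
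\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Fix a prime $p$, and let $\C_n$ be the category of finite $p$-local spectra that are acyclic for $K(n-1)$. Hopkins and Smith \cite{HS} showed that every non-zero thick subcategory of finite $p$-local spectra is one of the $\C_n$. Thomason \cite{Th} showed that the dense triangulated subcategories of $\C_n$ correspond to the subgroups of $K_0(\C_n)$. Building on work of Adams, Chebolu \cite{Che} used this to refine the chromatic tower. For $n\ge1$ he considered the Euler characteristic
\[
\chi_n\colon K_0(\C_n)\to\Z,\qquad \chi_n(X)=\sum_i(-1)^i\log_p|\bp{n-1}_iX|.
\]
Let $l_n$ be the positive generator of its image. The main theorem of \cite{Che} says that $\chi_n$ vanishes on $\C_{n+1}$. Hence the subcategories
\[
\C_n^k=\{X\in\C_n : \chi_n(X)\equiv0 \bmod l_nk\},\qquad k\ne1,
\]
lie strictly between $\C_{n+1}$ and $\C_n$.

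The integer $l_n$ in this definition is left undetermined. It is a power of $p$, because there are generalised Moore spectra whose exponents are powers of $p$. It equals $1$ if the Smith--Toda complex $V(n-1)$ exists. Chebolu records a conjecture of Ravenel that $p^f$ divides $l_{(p-1)f+1}$ for $(p,f)\ne(2,1)$.

Levy \cite{Le} has since computed $K_0(\C_2)$. In the same paper he announces a theorem, joint with Burklund, that $\chi_n$ becomes an isomorphism after inverting $p$. So apart from the torsion in $K_0(\C_n)$, what remains of the classification problem is the value of $l_n$.

Let $\Sn$ be the Morava stabiliser group of height $n\ge1$, and let $m_n$ be the largest order of a finite $p$-subgroup of $\Sn$. By Hewett \cite{He}, such a subgroup is cyclic or is the quaternion group $Q_8$, and
\[
m_n=\begin{cases}
1 & \text{if } p-1\nmid n,\\
8 & \text{if } p=2 \text{ and } n\equiv2 \bmod 4,\\
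p^{1+\nu_p(n)} & \text{otherwise.}
\end{cases}
\]
The following is proposed in \cite[Question 7.4]{Le}; see also \cite{CH}.

\begin{conj}[Levy]
$l_{n+1}=m_n$.
\end{conj}

For $n\le2$, the divisibility $m_n\mid l_{n+1}$ can be read off from $ko$ and $tmf$. The best general result is due to Carrick and Hill \cite{CH}. They prove that $2^{1+\nu_2(n)}$ divides $l_{n+1}$ when $p=2$, and they ask how the quaternion group can be brought in. Their proof uses connective models of higher real $K$-theory built from Real bordism. To our knowledge, no comparable result was available at odd primes for $n>2$.

\subsection{Main results}
We prove the divisibility predicted by Levy's conjecture in all cases.

\begin{thmA}
Let $p$ be any prime and let $n\ge1$. If $G$ is a finite $p$-subgroup of $\Sn$ and $X\in\C_{n+1}$, then $|G|$ divides $\chi_{n+1}(X)$. Equivalently, $m_n$ divides $l_{n+1}$.
\end{thmA}

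Thus a spectrum in $\C_{n+1}$ satisfies, besides Chebolu's relation $\chi_n(X)=0$, the further relation $\chi_{n+1}(X)\equiv0 \bmod m_n$. At odd primes we get $p^{1+\nu_p(f)}\mid l_{(p-1)f+1}$, which includes the case $f=1$ of Ravenel's conjecture. At the prime $2$ we recover the theorem of Carrick and Hill, and improve their bound from $4$ to $8$ for every $n\equiv 2\bmod 4$. Corollary \ref{cor} gives applications to $v_n$ self maps and to the realisation of modules over the Steenrod algebra.

The case $G=Q_8$ with $n\ge6$ uses Chai's invariant ideal conjecture, which is proved in the two recent preprints \cite{Ma,O1}; see Theorem \ref{chai}. No other case depends on those preprints. We do not use the announced theorem of Burklund and Levy.

We have not been able to prove the reverse divisibility $l_{n+1}\mid m_n$, so Levy's conjecture itself remains open. See section \ref{sec:questions}.

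The idea of dividing an Euler characteristic by $|G|$ by means of the homotopy fixed points $E^{hG}$ of Morava $E$-theory comes from \cite{Le,CH}. The difficulty is that the homotopy groups of $\tau_{\ge0}E^{hG}\wedge X$ can be infinite. Carrick and Hill replace $E^{hG}$ by a smaller spectrum. We keep $E^{hG}$, and instead give its homotopy groups a $p$-adic length.

Let $R$ be a complete noetherian local ring with finite residue field $k$ of characteristic $p$. Let $\gamma$ be an automorphism of $R$ that induces the identity on $k$. Write $\A(R,\gamma)$ for the abelian category of finitely generated $R$-modules that are killed by a power of $p$ and carry a $\gamma$-semilinear endomorphism. We regard $k$ as an object by giving it the identity map. Call $\gamma$ \emph{isolated} if, for every $e\ge1$, the only prime of $R$ that contains $p$ and all the elements $\gamma^e(a)-a$ is the maximal ideal.

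\begin{thmB}
If $\gamma$ is isolated, there is a homomorphism $\lambda\colon K_0(\A(R,\gamma))\to\Z_p$ with $\lambda[k]=1$.
\end{thmB}

We will take $R=\pi_0E^{hG}$, with $\gamma$ an element of infinite order in the centraliser of $G$. The function $\lambda$ is built from the local term of the Woods Hole fixed point formula \cite{AB}, together with the classical congruence for traces of $p^j$th powers of matrices. For related uses of Lefschetz formulae, see Takata \cite{Ta} for $p$-power torsion coefficients and Strauch \cite{St} for Lubin--Tate space.

\subsection{Organisation}
Section \ref{sec:prelim} collects background on finite spectra and Morava $E$-theory. Section \ref{sec:length} is pure commutative algebra and proves Theorem B; it can be read on its own. Section \ref{sec:euler} computes an Euler characteristic attached to $E^{hG}$. Section \ref{sec:proof} proves Theorem A and draws some consequences. We end with questions.

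\section{Finite spectra and Morava $E$-theory}\label{sec:prelim}

In this section we first describe $\chi_n$ in terms of Landweber filtrations. We then record the properties of $E^{hG}$ that we need, and study fixed points on Lubin--Tate space.

\subsection{Landweber filtrations}
Put $v_0=p$ and $I_j=(v_0,\dots,v_{j-1})$. Let $\N$ be the abelian category of $BP_*BP$-comodules that are finitely presented over $BP_*$. Let $\PP\subset\N$ consist of those that are free over $BP_*$. We use the following facts \cite{CS,La}.

\begin{itemize}
\item[(L1)] Every $N\in\N$ has a finite filtration with quotients of the form $\Sigma^dBP_*/I_j$, where $0\le j<\infty$. If $N\in\PP$, we can take every $j$ to be $0$.
\item[(L2)] Every $N\in\N$ has a finite resolution by objects of $\PP$.
\item[(L3)] For a finite spectrum $X$ there are cofibre sequences of finite spectra $X_{s+1}\to Z_s\to X_s$, with $X_0=X$ and $X_s=0$ for large $s$, such that $BP_*Z_s\in\PP$ and $BP_*Z_s\to BP_*X_s$ is onto.
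\end{itemize}

For $j\ge1$, let $\N_j$ consist of the $N\in\N$ with $v_{j-1}^{-1}N=0$. These are the comodules for which only the $I_i$ with $i\ge j$ occur in (L1). If $X\in\C_j$ then $BP_*X\in\N_j$.

\begin{lemma}\label{count}
Let $\sigma$ be a function from $\N_j$ to an abelian group that is additive on short exact sequences and satisfies $\sigma(\Sigma N)=-\sigma(N)$. Then
\[
\sigma(BP_*X)=\chi_j(X)\,\sigma(BP_*/I_j)\qquad\text{for all } X\in\C_j.
\]
\end{lemma}

\begin{proof}
The exact sequences
\begin{equation}\label{eq:vi}
0\to\Sigma^{2(p^i-1)}BP_*/I_i\xrightarrow{v_i}BP_*/I_i\to BP_*/I_{i+1}\to0
\end{equation}
show that $\sigma(BP_*/I_{i+1})=0$ for $i\ge j$. Fix a filtration (L1) of $BP_*X$, and let $a$ be the sum of $(-1)^d$ over the quotients $\Sigma^dBP_*/I_j$. Then $\sigma(BP_*X)=a\,\sigma(BP_*/I_j)$ for every $\sigma$. To identify $a$, take
\[
\sigma(N)=\sum_{s,i}(-1)^{s+i}\log_p\bigl|\Tor^{BP_*}_{s,i}(\bp{j-1}_*,N)\bigr|.
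\]
For $N=BP_*/I_j$ the total $\Tor$ group is $\F_p$ in bidegree $(0,0)$. By \eqref{eq:vi} and (L1) it is finite for all $N\in\N_j$. The spectral sequence given by (L3) shows that $\sigma(BP_*X)=\chi_j(X)$. Hence $a=\chi_j(X)$.
\end{proof}

If $X\in\C_{j+1}$ then $a=0$, so this also recovers Chebolu's theorem that $\chi_j$ vanishes on $\C_{j+1}$.

\subsection{Homotopy fixed points}
Fix $n\ge1$ and put $k=\F_{p^n}$. Let $E$ be the Morava $E$-theory of the Honda formal group of height $n$ over $k$. Thus
\[
E_0=W(k)[[u_1,\dots,u_{n-1}]],\qquad E_*=E_0[u^{\pm1}].
\]
The ring $E_*$ is Landweber exact, and $v_j$ maps to $u_j$ times a power of $u$ for $0<j<n$. We also write $I_j$ for the ideal $(p,u_1,\dots,u_{j-1})$ of $E_0$. The maximal ideal is $\m=I_n$.

The group $\Sn$ is the group of units in the maximal order of the central division algebra $D$ over $\Q_p$ of invariant $1/n$. It acts on $E$ through $E_\infty$ ring maps \cite{GH}. Let $U\subset\Sn$ be the Sylow pro-$p$ subgroup. It is open, contains every finite $p$-subgroup, and acts trivially on $E_*/\m$.

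The next lemma is due to Hopkins and Ravenel, using a construction of J.~Smith \cite[\S8.3]{Ra}. We recall the argument.

\begin{lemma}\label{Y}
Let $G\subset U$ be finite. There is a non-zero finite $p$-local spectrum $Y$, with cells in non-negative even dimensions, such that $E_0Y/\m$ is a free $k[G]$-module.
\end{lemma}

\begin{proof}
Choose a complex projective space $Y_0$ so large that $G$ acts faithfully on $V=E_0Y_0/\m$ and $d=\dim V\ge2$. The partition $(p-1)(d-1,d-2,\dots,1)$ of $s=(p-1)\binom d2$ has no hook length divisible by $p$. Its Young symmetriser therefore gives an idempotent $\varepsilon\in\Z_{(p)}[\Sigma_s]$, and $\varepsilon V^{\otimes s}$ is the Steinberg module of $GL(V)$. This module is projective over $GL_d(\F_p)$. By the Jordan form, it is free over every subgroup of order $p$ of $GL(V)$. Abelian subgroups of $G$ are cyclic, so it is free over $G$ by Chouinard's theorem \cite{Cho}. Take $Y=\varepsilon Y_0^{\wedge s}$.
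\end{proof}

For finite $G\subset U$, put $R_G=\pi_0E^{hG}$. We will use the theorem of Hopkins and Ravenel that the spectral sequence $H^s(G;E_t)\Rightarrow\pi_{t-s}E^{hG}$ has a horizontal vanishing line on some finite page \cite[Chapter 8]{Ra}.

\begin{lemma}\label{noeth}
The ring $R_G$ is complete noetherian local with residue field $k$. Each $\pi_iE^{hG}$ is a finitely generated $R_G$-module, and so is $E_0$. The map $R_G\to E_0^G$ has nilpotent kernel, and there is a power $q$ of $p$ such that its image contains $a^q$ for all $a\in E_0^G$.
\end{lemma}

\begin{proof}
The ring $A=E_0^G$ is complete noetherian local with residue field $k$. The ring $E_0$ and each group $H^s(G;E_t)$ are finite over $A$. Let $A'\subset A$ be the image of $R_G$, that is, the subring of permanent cycles. There are only finitely many non-zero differentials $d_r$, and each is a derivation with values in a group killed by $|G|$. So for some power $q$ of $p$, the ring $A'$ contains $qA$ and all $q$th powers.

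The ring $A/p$ is finite over its subring of $q$th powers. Hence $A/q$ is finite over $A'$, and so is $A$. By the Eakin--Nagata theorem $A'$ is noetherian. It is local with residue field $k$, and it is complete because it is a submodule of the complete finite $A'$-module $A$. Finally, each $\pi_iE^{hG}$ has a finite multiplicative filtration whose quotients are $A'$-subquotients of the groups $H^s(G;E_t)$. The remaining claims follow.
\end{proof}

\subsection{Regular elements}
Call $\delta\in\Sn$ \emph{regular} if $[\Q_p(\delta):\Q_p]=n$. By a \emph{point} we mean a ring homomorphism $x\colon E_0\to K$, where $K$ is an algebraically closed field of characteristic $p$.

\begin{lemma}\label{regular}
If $\delta$ is regular and $x$ is a point with $x\circ\delta=x$, then $\ker x=\m$.
\end{lemma}

\begin{proof}
Put $B=E_0/\ker x$, and let $F$ be the universal deformation restricted to $B$. Since $\delta$ fixes the quotient map $E_0\to B$, it lifts to an automorphism $\tilde\delta$ of $F$ \cite{LT}. Suppose $\ker x\ne\m$. Then $F_K$ has height $h$ with $1\le h<n$. Its endomorphism ring is an order in a central division algebra of dimension $h^2$ over $\Q_p$, so $\tilde\delta$ satisfies a monic polynomial of degree $h$ over $\Z_p$. This identity holds over $B\subset K$, and hence over $k$. That contradicts the regularity of $\delta$.
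\end{proof}

For a subfield $L\subset D$ containing $\Q_p$, choose an integral element $\xi$ with $L=\Q_p(\xi)$, and put
\[
\gamma_L=\exp(p^2\xi)\in U\cap L.
\]
Taking logarithms shows that every positive power of $\gamma_L$ generates $L$.

An element $\gamma\in U$ that commutes with $G$ acts on the ring spectrum $E^{hG}$, and hence on $R_G$.

\begin{lemma}\label{lift}
Let $\gamma\in U$ commute with $G$. Let $\mathfrak p\subset R_G$ be a prime containing $p$ and all the elements $\gamma^e(a)-a$. Then there is a point $x$ lying over $\mathfrak p$, and it satisfies $x\circ\gamma^{e|G|}=x$.
\end{lemma}

\begin{proof}
The point exists because $R_G\to E_0$ is finite with nilpotent kernel. The points $x$ and $x\circ\gamma^e$ agree on the image of $R_G$. By Lemma \ref{noeth} they agree on $E_0^G$. Hence $x\circ\gamma^e=x\circ g$ for some $g\in G$. Since $g$ commutes with $\gamma$, the claim follows.
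\end{proof}

\section{A $p$-adic length function}\label{sec:length}

In this section we prove Theorem B. We embed $\Spec R/p$ in a smooth formal scheme, extend $\gamma$ so that its fixed point stays isolated, and take Lefschetz numbers of free resolutions.

\subsection{Reductions}
It suffices to show that for each $j\ge0$ there is a homomorphism $K_0(\A(R,\gamma))\to\Z/p^{j+1}$ sending $[k]$ to $1$. Indeed, the sets of such homomorphisms then form an inverse system of non-empty compact spaces, and any element of the limit will serve as $\lambda$. So fix $j$ and put $q=p^j$.

By d\'evissage we may assume $pR=0$. Then $R$ is a $k$-algebra and $\gamma$ is $k$-linear. Write $R=k[[y_1,\dots,y_r]]/\mathfrak a$ with $\mathfrak a\subset(y)^2$. Lift $\gamma$ to a $k$-algebra endomorphism $\phi_0$ of $k[[y]]$. This is an automorphism, since it is bijective on $(y)/(y)^2$, and it preserves $\mathfrak a$.

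\begin{lemma}\label{generic}
There are a field extension $k'$ of $k$ and a continuous $k'$-automorphism $\phi$ of $P=k'[[y]]$ such that $\phi\equiv\phi_0 \bmod \mathfrak aP$ and the ideal $(y_i-\phi^qy_i : 1\le i\le r)$ is $(y)$-primary.
\end{lemma}

\begin{proof}
Let $h$ run over a finite set of generators of $\mathfrak a$, and let $\mu$ run over the monomials in $y$ of degree less than $q$. Adjoin indeterminates $c_{i,h,\mu}$ to $k$ to obtain $k'$, and put
\[
\phi(y_i)=\phi_0(y_i)+\sum_{h,\mu}c_{i,h,\mu}\,h\mu .
\]
This defines an automorphism, because $\mathfrak a\subset(y)^2$. It is congruent to $\phi_0$ modulo $\mathfrak aP$, so $\phi(\mathfrak aP)=\mathfrak aP$. Put $J_e=(y_i-\phi^ey_i : 1\le i\le r)$. This ideal contains $g-\phi^eg$ for every $g\in P$, so $\phi(J_e)=J_e$. Since $\gamma$ is isolated, $J_q+\mathfrak aP$ is $(y)$-primary.

Suppose that $\mathfrak q\ne(y)$ is a prime containing $J_q$. Then $\mathfrak q\not\supset\mathfrak aP$. Let $K$ be the residue field of $\mathfrak q$, and let $d\le q$ be the least positive integer with $\mathfrak q\supset J_d$. Let $x_l\in K^r$ be the image of the vector $\phi^ly$. The points $x_0,\dots,x_{d-1}$ are distinct: if $x_l=x_{l'}$ with $l<l'<d$, then $\mathfrak q\supset\phi^l(J_{l'-l})=J_{l'-l}$.

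Let $\partial_{i,h,\mu}$ be the derivation of $P$ that applies $\partial/\partial c_{i,h,\mu}$ to coefficients. By the chain rule,
\[
\partial_{i,h,\mu}(\phi^dy)=\sum_{l=0}^{d-1}\phi^l(h)\,\mu(\phi^ly)\,T_l\,\mathbf e_i .
\]
Here $\mathbf e_i$ is the $i$th basis vector, and the $T_l$ are Jacobian matrices that do not depend on $(i,h,\mu)$, with $T_{d-1}=1$. Some polynomial over $K$ of degree less than $d$ vanishes at $x_0,\dots,x_{d-2}$ and equals $1$ at $x_{d-1}$. Also $\phi^{d-1}(h)\notin\mathfrak q$ for some $h$. Therefore the vectors $\partial_{i,h,\mu}(y-\phi^dy)$ span $K^r$ modulo $\mathfrak q$.

It follows that the $r$ elements $y_i-\phi^dy_i$ are linearly independent in $\mathfrak qP_{\mathfrak q}/\mathfrak q^2P_{\mathfrak q}$. Since $P_{\mathfrak q}$ is regular, $\mathfrak q$ has height at least $r$. This contradicts $\mathfrak q\ne(y)$.
\end{proof}

Flat base change along $k[[y]]\to P$ gives an exact functor $\A(R,\gamma)\to\A(P,\phi)$ that takes $k$ to $k'$. Here we use that $\phi$ and $\phi_0$ agree on $P/\mathfrak aP$, and $\A(P,\phi)$ is defined as before.

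A semilinear endomorphism of a module lifts to any free cover, and $P$ is regular. So every object of $\A(P,\phi)$ has a finite resolution by objects that are free over $P$. By the resolution theorem, it is enough to define an additive function on the free objects.

\subsection{Residues}
Let $\Lambda$ be the quotient by $p^{j+1}$ of a complete discrete valuation ring with uniformiser $p$ and residue field $k'$. Lift $\phi$ to a continuous $\Lambda$-automorphism of $\Lambda[[y]]$ preserving $(y)$, which we still call $\phi$.

Let $f=(f_1,\dots,f_r)$ generate an ideal of $\Lambda[[y]]$ whose radical is the maximal ideal. The Grothendieck residue $\Res[\omega/f]\in\Lambda$ of a form $\omega=g\,dy_1\wedge\dots\wedge dy_r=g\,dy$ has the following properties \cite[III.9]{Ha}, \cite[Appendix A]{Con}.

\begin{itemize}
\item[(R1)] It is $\Lambda$-linear in $g$, it vanishes for $g\in(f)$, and $\Res[dy/y]=1$.
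\item[(R2)] If $f'=Tf$ is another such sequence, for some matrix $T$, then $\Res[\det(T)\,\omega/f']=\Res[\omega/f]$.
\item[(R3)] It is unchanged when a continuous $\Lambda$-automorphism is applied to both $\omega$ and $f$.
\end{itemize}

From now on take $f_i=y_i-\phi^qy_i$, which is allowed by Lemma \ref{generic}. Put $\rho(g)=\Res[g\,dy/f]$. Note that $\phi^qg\equiv g \bmod (f)$ for all $g$.

\begin{lemma}\label{inv}
$\rho(\phi g)=\rho(g)$ for all $g\in\Lambda[[y]]$.
\end{lemma}

\begin{proof}
Taylor's formula gives $\phi(f)=Tf$, where $T$ is congruent modulo $(f)$ to the Jacobian matrix $J$ of $\phi$. Since $J$ is invertible, so is $T$, and therefore $(\phi f)=(f)$. Using (R3), (R1) and (R2) in turn,
\[
\rho(g)=\Res[\phi(g)\det J\,dy/\phi f]=\Res[\phi(g)\det T\,dy/\phi f]=\rho(\phi g). \qedhere
\]
\end{proof}

\subsection{Proof of Theorem B}
For square matrices $B_0,\dots,B_{q-1}$ of the same size over $\Lambda[[y]]$, put
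\[
\langle B_0,\dots,B_{q-1}\rangle=\rho\bigl(\tr(B_0\,\phi(B_1)\cdots\phi^{q-1}(B_{q-1}))\bigr).
\]
This is multilinear over $\Lambda$. It is invariant under cyclic permutations, by Lemma \ref{inv} and the congruence $\phi^qB_0\equiv B_0 \bmod (f)$.

Let $M$ be a free object of $\A(P,\phi)$. In a basis, its endomorphism is $v\mapsto\bar B\phi(v)$ for some matrix $\bar B$. Lift $\bar B$ to a matrix $B$ over $\Lambda[[y]]$, and define
\[
\lambda_j(M)=\langle B,\dots,B\rangle\in\Lambda .
\]

\emph{Independence of the lift.} Replace $B$ by $B+pC$ and expand. There is one term for each subset $w\subset\Z/q$ of positions filled by $pC$. Terms in the same rotation orbit are equal. If $w\ne\emptyset$ has an orbit of size $p^i$, then $|w|\ge p^{j-i}$. So this orbit contributes a multiple of $p^{i+p^{j-i}}$. That is zero in $\Lambda$, since $i+p^{j-i}\ge j+1$.

\emph{Independence of the basis.} A change of basis replaces $B$ by $T^{-1}B\,\phi(T)$ for an invertible matrix $T$. Modulo $(f)$, this conjugates the product $B\,\phi(B)\cdots\phi^{q-1}(B)$ by $T$.

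\emph{Additivity.} For a short exact sequence of free objects, choose $B$ block triangular.

We thus have a homomorphism $\lambda_j\colon K_0(\A(P,\phi))\to\Lambda$. To evaluate it on $k'$, regard $y$ as a row vector and write $\phi(y)=yC$ over $\Lambda[[y]]$. The reductions of the exterior powers of $C$ make the Koszul complex on $y$ into a resolution of $k'$ in $\A(P,\phi)$. Put $C_q=C\,\phi(C)\cdots\phi^{q-1}(C)$. Then $\phi^q(y)=yC_q$, so $f=y(1-C_q)$. By (R2) and (R1),
\[
\lambda_j[k']=\rho\Bigl(\sum_i(-1)^i\tr\textstyle\bigwedge^iC_q\Bigr)=\rho(\det(1-C_q))=\Res[dy/y]=1 .
\]
Finally, $\Z/p^{j+1}$ is self-injective, so there is an additive map $\Lambda\to\Z/p^{j+1}$ sending $1$ to $1$. Composing gives the required homomorphism. \qed

\section{Euler characteristics from homotopy fixed points}\label{sec:euler}

In this section we attach to $E^{hG}$ an Euler characteristic on $\C_{n+1}$, and show that up to torsion it is proportional to $\chi_{n+1}$.

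Fix a finite subgroup $G\subset U$ and an element $\gamma\in U$ commuting with $G$. Put $t_G=\tau_{\ge0}E^{hG}$. Let $X\in\C_{n+1}$. Then $E^{hG}\wedge X=(E\wedge X)^{hG}=0$, so
\[
t_G\wedge X\simeq\Sigma^{-1}(\tau_{<0}E^{hG})\wedge X .
\]
Thus $t_G\wedge X$ has only finitely many non-zero homotopy groups. By Lemma \ref{noeth} they are objects of $\A(R_G,\gamma)$, and we define
\[
\theta_G(X)=\sum_i(-1)^i[\pi_i(t_G\wedge X)]\in K_0(\A(R_G,\gamma)).
\]
This is additive on cofibre sequences. Choose $Y$ as in Lemma \ref{Y}, let $b>0$ be its number of cells, and put $V_i=E_{2i}Y/\m$.

\begin{prop}\label{prop}
For $X\in\C_{n+1}$ and all sufficiently large $a$,
\begin{equation}\label{eq:main}
b\,\theta_G(X)=\chi_{n+1}(X)\sum_{i=a+1}^{a+p^n-1}[V_i^G].
\end{equation}
Consequently $b\,\theta_G(X)=(p^n-1)\,\frac{b}{|G|}\,\chi_{n+1}(X)\,[k]$.
\end{prop}

\begin{proof}
Each $V_i$ is free over $k[G]$, so $V_i^G$ has dimension $b/|G|$. The skeleta of $Y$ give $V_i$ a filtration on whose quotients $U$ acts trivially. Hence $[V_i^G]=\frac b{|G|}[k]$, and the second formula follows from the first. We prove the first in three steps.

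Call a $G$-module \emph{acyclic} if its cohomology vanishes in positive degrees. The quotients of the $\m$-adic filtration of $E_{2i}Y$ are the finite free $k[G]$-modules $\m^s/\m^{s+1}\otimes_kV_i$. So $E_{2i}Y$ is acyclic. Put
\[
t'=(\tau_{\ge0}(E\wedge Y))^{hG},\qquad M_*=\pi_*\tau_{\ge0}(E\wedge Y).
\]
By acyclicity $\pi_*t'=M_*^G$, so $t'$ is the connective cover of $E^{hG}\wedge Y$.

\emph{Step 1: $b\,\theta_G(X)=\sum_i(-1)^i[\pi_i(t'\wedge X)]$.}
The cells of $Y$ show that $b\,\theta_G(X)=\theta_G(Y\wedge X)$. The cofibre of the natural map $t_G\wedge Y\to t'$ has finitely many non-zero homotopy groups, each finitely generated over $R_G$. Using its Postnikov tower, it suffices to show that $\sum_i(-1)^i[H_i(X;M)]=0$ when $M$ is one of these groups. For a finite abelian $p$-group $H$, induction on $|H|$ gives
\[
[H\otimes M]-[\Tor(H,M)]=\log_p|H|\cdot\bigl([M/p]-[M[p]]\bigr),
\]
where $M[p]$ is the kernel of $p$ on $M$. By the universal coefficient theorem,
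\[
\sum_i(-1)^i[H_i(X;M)]=\chi_1(X)\bigl([M/p]-[M[p]]\bigr).
\]
This is zero, since $X\in\C_2$.

\emph{Step 2: passage to comodules.}
For a comodule $N$, the coaction gives a natural action of $U$ on $E_*Y\otimes_{BP_*}N$. For $N=BP_*Z$ this is the usual action on $E_*(Y\wedge Z)$. If $P\in\PP$, then $M_*\otimes_{BP_*}P$ is a $U$-submodule of $E_*Y\otimes_{BP_*}P$, because $BP_*BP$ lies in non-negative degrees. It vanishes in low degrees and is the whole module in high degrees. By (L1) it is acyclic in each degree. Therefore
\[
\Phi(P)=(M_*\otimes_{BP_*}P)^G
\]
is an exact functor on $\PP$. If $Z$ is finite with $BP_*Z\in\PP$, then the homotopy fixed point spectral sequence collapses and gives $\pi_*(t'\wedge Z)=\Phi(BP_*Z)$, naturally in $Z$.

By (L2), $\Phi$ has left derived functors $L_s\Phi$ on $\N$. They are computed from any finite resolution $P_\bullet\to N$ by objects of $\PP$. Their values are graded, and $L_s\Phi(N)_i=0$ for $i\ll0$. For $i\gg0$, Landweber exactness shows that $(M_*\otimes_{BP_*}P_\bullet)_i$ is a finite resolution of $(E_*Y\otimes_{BP_*}N)_i$ by acyclic modules. Hence, for $i\gg0$,
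\begin{equation}\label{eq:high}
L_0\Phi(N)_i=(E_*Y\otimes_{BP_*}N)_i^G,\qquad L_s\Phi(N)_i=0\ \text{ for } s>0.
\end{equation}
If $N\in\N_{n+1}$ then $E_*Y\otimes_{BP_*}N=0$. So only finitely many of the groups $L_s\Phi(N)_i$ are non-zero, and we may define
\[
\sigma(N)=\sum_{s,i}(-1)^{s+i}[L_s\Phi(N)_i]\in K_0(\A(R_G,\gamma)).
\]
This satisfies the hypotheses of Lemma \ref{count}. The finite filtration (L3) gives a spectral sequence
\[
E^2_{s,i}=L_s\Phi(BP_*X)_i\Longrightarrow\pi_{s+i}(t'\wedge X)
\]
in $\A(R_G,\gamma)$. Together with Step 1 and Lemma \ref{count}, it shows that
\[
b\,\theta_G(X)=\sigma(BP_*X)=\chi_{n+1}(X)\,\sigma(BP_*/I_{n+1}).
\]

\emph{Step 3: the value of $\sigma(BP_*/I_{n+1})$.}
Put $c_i=\sum_s(-1)^s[L_s\Phi(BP_*/I_n)_i]$. This is defined since $n\ge1$. It is zero for $i\ll0$ and for odd $i\gg0$. By \eqref{eq:high}, $c_{2i}=[V_i^G]$ for $i\gg0$. The sequence \eqref{eq:vi} for $v_n$ gives
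\[
\sigma(BP_*/I_{n+1})=\sum_i(-1)^i\bigl(c_i-c_{i-2(p^n-1)}\bigr).
\]
This sum telescopes to $\sum_{i=a+1}^{a+p^n-1}[V_i^G]$ for large $a$.
\end{proof}

\begin{rem}\label{natural}
We will need the naturality of this proof. Every module in it is obtained from the modules $\pi_it_G$ and $(E_iY)^G$ by forming kernels, cokernels and extensions. The same $Y$ can be used for any subgroup $H\subset G$. All the exact sequences and spectral sequences above are compatible with restriction from $G$ to $H$, and with the actions of the normalisers of $G$ and $H$ in $U$. Classes in $K_0$ are taken only of modules killed by a power of $p$.
\end{rem}

\section{Proof of Theorem A}\label{sec:proof}

For cyclic groups, Theorem A follows at once from Theorem B and Proposition \ref{prop}. The quaternion group has too small a centraliser for this, and needs a further argument. We treat the two cases in turn and then give some applications.

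\subsection{Cyclic subgroups}
Let $G$ be cyclic. Choose a maximal subfield $L\subset D$ containing $G$, and put $\gamma=\gamma_L$. Every positive power of $\gamma$ is regular. By Lemmas \ref{lift} and \ref{regular}, $\gamma$ is an isolated automorphism of $R_G$. Apply the homomorphism $\lambda$ of Theorem B to Proposition \ref{prop}. Since $\Z_p$ is torsion-free, we get
\[
|G|\cdot\lambda(\theta_G(X))=(p^n-1)\,\chi_{n+1}(X)\quad\text{in }\Z_p.
\]
Hence $|G|$ divides $\chi_{n+1}(X)$. This proves Theorem A for all odd $p$, and for cyclic $G$ when $p=2$.

\subsection{The quaternion group}
Now let $p=2$ and $n=2f$ with $f$ odd, and let $Q\subset U$ be isomorphic to $Q_8$. Its centre $C_2=\{\pm1\}$ is central in $U$ and acts trivially on $E_0$. The group $Q$ spans a quaternion algebra in $D$, whose centraliser is a central division algebra of dimension $f^2$. Let $L$ be a maximal subfield of this centraliser, and put $\gamma=\gamma_L$.

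Write $R=R_Q$ and $R'=R_{C_2}$. The group $U/C_2$ acts on $R'$, and the proof of Lemma \ref{noeth} shows that $R'$ is finite over $R$. The restriction and transfer maps between $\pi_*E^{hQ}$ and $\pi_*E^{hC_2}$ commute with $\gamma$ and satisfy
\begin{equation}\label{eq:tr}
\tr(a\cdot\res a')=\tr(a)\,a',\qquad \res\tr(a)=\sum_{g\in Q/C_2}g(a).
\end{equation}
So $\mathfrak t=\tr(R')$ is a $\gamma$-stable ideal of $R$. It is proper, since $\res\tr(a)$ has residue $4a=0$ in $k$.

\begin{lemma}\label{branch}
The automorphism $\gamma$ of $R/\mathfrak t$ is isolated.
\end{lemma}

\begin{proof}
Let $\mathfrak p\supset\mathfrak t$ be a prime of $R$ containing $2$ and all $\gamma^e(a)-a$. By Lemma \ref{lift} there is a point $x$ over $\mathfrak p$ with $x\circ\gamma^{8e}=x$. The sum of the four homomorphisms $x\circ g$, for $g\in Q/C_2$, vanishes on $R'$. By the linear independence of characters, two of them agree on $R'$. By Lemma \ref{noeth} they agree on $E_0$. Hence $x$ is fixed by an element $i\in Q$ of order $4$.

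The element $\delta=i\gamma^{8e}$ therefore fixes $x$. The field $\Q_2(\delta)$ contains $\Q_2(\delta^4)=L$, and hence contains $i$. Since $f$ is odd, it has degree $2f=n$. Now apply Lemma \ref{regular}.
\end{proof}

Theorem B thus gives a length function on modules supported on $V(\mathfrak t)$. Away from $V(\mathfrak t)$ we will compare $E^{hQ}$ with $E^{hC_2}$, on which all of $U$ acts. For this we need the following theorem. It was conjectured by Chai \cite{Chai} (see also \cite{BHN}) and is proved in \cite[Theorem 1.1]{O1} and in \cite{Ma}.

\begin{thm}\label{chai}
The proper radical ideals of $E_0$ that are stable under an open subgroup of $\Sn$ are exactly $0,I_1,\dots,I_n$.
\end{thm}

We only use ideals that contain $p$. For $n=2$ that part of the theorem is trivial.

\begin{lemma}\label{constants}
For $1\le j\le n$, the $U$-invariant subfield of the fraction field of $E_0/I_j$ is $k$.
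\end{lemma}

\begin{proof}
We may assume $j<n$. The ring $E_0/I_j=k[[u_j,\dots,u_{n-1}]]$ is factorial. Let $z\ne0$ be invariant. Its divisors of zeros and poles are $U$-stable, so Theorem \ref{chai} shows that $z$ is $u_j^a$ times a unit, for some $a\in\Z$.

Suppose $a\ne0$. Then $w=v_j^a/z$ is an invariant homogeneous unit of $E_*/I_j$, of degree $2c$ with $c\ne0$. Reduce $w$ modulo $I_{n-1}$. The element $v_{n-1}^{c}\,w^{1-p^{n-1}}$ is an invariant element of $k((u_{n-1}))$ of valuation $c\neq0$. So $k((u_{n-1}))$ is finite over its invariant subfield, and $U$ acts on $E_0/I_{n-1}$ through a finite group. Then, for a maximal subfield $L'$ of $D$, some power of $\gamma_{L'}$ acts trivially on $E_0/I_{n-1}$. This contradicts Lemma \ref{regular}.

Thus every non-zero invariant $z$ is a unit of $E_0/I_j$. Applying this to $z$ minus its constant term shows that $z\in k$.
\end{proof}

Let $\M$ be the abelian category of finitely generated $R'$-modules that are killed by a power of $2$ and carry a semilinear action of $U/C_2$.

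\begin{lemma}\label{KM}
The group $K_0(\M)$ is free abelian, and $K_1(\M)$ is torsion.
\end{lemma}

\begin{proof}
By Lemma \ref{noeth}, the map $\Spec E_0/2\to\Spec R'/2$ is a $U$-equivariant homeomorphism. By Theorem \ref{chai}, the support of a non-zero object of $\M$ is therefore $V(I_j)$ for some $1\le j\le n$. Let $\M_j$ consist of the objects supported in $V(I_j)$, and put $\M_{n+1}=0$.

Localisation at the generic point $\eta$ of $V(I_j)$ is exact on $\M_j$ and has kernel $\M_{j+1}$. So it gives a faithful exact functor from $\M_j/\M_{j+1}$ to modules of finite length. In particular, every object of $\M_j/\M_{j+1}$ has finite length.

A simple object localises to a finite dimensional vector space over the residue field $\kappa$ of $\eta$, with a semilinear action of $U$. The equivariant endomorphisms of such a space are finite dimensional over $\kappa^U$, which is finite by Lemma \ref{constants}. So the endomorphism rings of the simple objects are finite fields. By d\'evissage, $K_0(\M_j/\M_{j+1})$ is free and $K_1(\M_j/\M_{j+1})$ is torsion.

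Now use descending induction on $j$ and the localisation sequence \cite{Qu}. The boundary map $K_1(\M_j/\M_{j+1})\to K_0(\M_{j+1})$ goes from a torsion group to a free group, so it vanishes. Hence $K_0(\M_j)$ is free and $K_1(\M_j)$ is torsion.
\end{proof}

Consider triples $(M,F,\iota)$ of the following kind:
\begin{itemize}
\item $M$ is a finitely generated $R$-module with a $\gamma$-semilinear endomorphism;
\item $F$ is a finitely generated $R'$-module with a semilinear action of $U/C_2$;
\item $\iota\colon M\to F^Q$ is $R$-linear and commutes with $\gamma$.
\end{itemize}
These form an abelian category. Call a triple \emph{good} if the kernel and cokernel of $\iota$ are supported on $V(\mathfrak t)$.

By \eqref{eq:tr}, an element of $\mathfrak t$ acts on $F$ as the norm of an additive endomorphism. So $\mathfrak t$ kills $H^1(Q/C_2;F)$, and $F\mapsto F^Q$ is exact after localising at any prime outside $V(\mathfrak t)$. Hence good triples are closed under kernels, cokernels and extensions. Let $\B$ be the abelian category of good triples killed by a power of $2$.

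\begin{lemma}\label{extend}
There is a homomorphism $\lambda\colon K_0(\B)\to\Z_2$ with $\lambda[(k,0,0)]=1$.
\end{lemma}

\begin{proof}
The exact functor $\B\to\M$ that sends $(M,F,\iota)$ to $F$ has the fully faithful right adjoint $F\mapsto(F^Q,F,\mathrm{id})$. Its kernel is the subcategory $\A_{\mathfrak t}\subset\A(R,\gamma)$ of objects supported on $V(\mathfrak t)$. So $\M\simeq\B/\A_{\mathfrak t}$ by \cite[III.2]{Ga}, and we have an exact sequence
\[
K_1(\M)\to K_0(\A_{\mathfrak t})\to K_0(\B)\to K_0(\M)\to0 .
\]
By d\'evissage, $K_0(\A_{\mathfrak t})=K_0(\A(R/\mathfrak t,\gamma))$. Theorem B and Lemma \ref{branch} give a homomorphism from this group to $\Z_2$ that sends $[k]$ to $1$. It kills the image of $K_1(\M)$, which is torsion. It then extends to $K_0(\B)$, because $K_0(\M)$ is free.
\end{proof}

We can now finish the proof of Theorem A. Choose $Y$ for the group $Q$. The triples $((E_iY)^Q,(E_iY)^{C_2},\mathrm{id})$ are clearly good.

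The triples $(\pi_it_Q,\pi_it_{C_2},\res)$ are also good. Indeed, let $a\in R'$. If $\res z=0$, then $\tr(a)z=0$ by \eqref{eq:tr}. If $z'\in\pi_it_{C_2}$ is $Q$-invariant, then $\tr(a)z'=\res\tr(az')$.

So by Remark \ref{natural}, the proof of Proposition \ref{prop} can be run for $Q$ and $C_2$ together inside the category of good triples. Put
\[
\theta(X)=\sum_i(-1)^i\bigl[(\pi_i(t_Q\wedge X),\,\pi_i(t_{C_2}\wedge X),\,\res)\bigr]\in K_0(\B).
\]
Then \eqref{eq:main} becomes
\[
b\,\theta(X)=\chi_{n+1}(X)\sum_{i=a+1}^{a+2^n-1}\bigl[(V_i^Q,V_i^{C_2},\mathrm{id})\bigr].
\]
The triple $(V_i^Q,V_i^{C_2},\mathrm{id})$ is an extension of $(V_i^Q,0,0)$ by $(0,V_i^{C_2},0)$, and both of these lie in $\B$. Filtering by the skeleta of $Y$, we see that its class is $\frac b8[(k,0,0)]+\frac b2[(0,k,0)]$. Applying Lemma \ref{extend} gives
\[
8\,\lambda(\theta(X))=(2^n-1)\bigl(1+4\lambda[(0,k,0)]\bigr)\,\chi_{n+1}(X)\quad\text{in }\Z_2.
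\]
The first two factors on the right are units, so $8$ divides $\chi_{n+1}(X)$. This completes the proof of Theorem A. \qed

\subsection{Consequences}

\begin{cor}\label{cor}
Let $n\ge1$.
\begin{enumerate}
\item If $X\in\C_n$ has a $v_n$ self map of degree $2j(p^n-1)$ with $j>0$, then $m_n$ divides $j\,\chi_n(X)$.
\item If there is a finite spectrum with $BP$-homology $BP_*/(p^{i_0},v_1^{i_1},\dots,v_n^{i_n})$, then $m_n$ divides $i_0i_1\cdots i_n$.
\item Suppose that $X$ is finite and that $H^*(X;\F_p)$ is free over the exterior algebra on the Milnor primitives $Q_0,\dots,Q_n$, with generators in degrees $d_1,\dots,d_r$. Then $m_n$ divides $\sum_i(-1)^{d_i}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Let $C\in\C_{n+1}$ be the cofibre of the self map. The long exact sequence shows that $\chi_{n+1}(C)$ is the sum of $(-1)^i\log_p|\bp n_iX|$ over any $2j(p^n-1)$ consecutive large degrees. Applied to multiplication by $v_n$ on $\bp n\wedge X$, the same argument shows that the sum over $2(p^n-1)$ consecutive large degrees is $\chi_n(X)$. So $\chi_{n+1}(C)=j\,\chi_n(X)$.

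(2) Such a spectrum lies in $\C_{n+1}$ and has $\chi_{n+1}=i_0i_1\cdots i_n$.

(3) The cohomology of $\bp n\wedge X$ is free over the Steenrod algebra on generators in degrees $d_i$. So $\bp n\wedge X\simeq\bigvee_i\Sigma^{d_i}H\F_p$. Hence $X\in\C_{n+1}$ and $\chi_{n+1}(X)=\sum_i(-1)^{d_i}$.
\end{proof}

At the prime $2$, statement (2) with the bound $2^{1+\nu_2(n)}$ is due to Carrick and Hill \cite{CH}. For Smith--Toda complexes at primes $p\ge7$, Nave's theorem \cite{Na} that $V((p+1)/2)$ does not exist is stronger than (2). Theorem A, however, applies to every finite spectrum of type $n+1$, however many cells it has.

\section{Questions}\label{sec:questions}

\subsection{The value of $l_{n+1}$}
By Theorem A, Levy's conjecture is now equivalent to the existence, for each $p$ and $n$, of one spectrum $X\in\C_{n+1}$ with $\chi_{n+1}(X)=m_n$. Our method gives no way of constructing such a spectrum.

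One exists whenever $V(n)$ does, and by \cite{O2} this happens at some prime for every $n$. For $(p,n)=(2,1)$ one is given in \cite{Le}. For $(p,n)=(2,2)$ one can take the cofibre of the $v_2^1$ self map of Bhattacharya and Egger \cite{BE}. So Theorem A is sharp in these cases.

In general the conjectures of Levy and Ravenel are incompatible. For odd $p$, the first predicts $l_{2p-1}=p$ and the second predicts $p^2\mid l_{2p-1}$. Theorem A is consistent with both. Which of them holds?

\subsection{Torsion classes}
Proposition \ref{prop} shows that
\[
|G|\,\theta_G(X)-(p^n-1)\,\chi_{n+1}(X)\,[k]
\]
is killed by $b/|G|$. Is this class ever non-zero? If so, it gives an Euler characteristic on $\C_{n+1}$ that is not determined by $\chi_{n+1}$, and hence a dense triangulated subcategory that is not one of the $\C_{n+1}^k$.

\end{document}
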